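\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\rest}{\upharpoonright}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1:}}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1}:}
\newcommand{\done}{\qed\par\medskip}

\title[$\boldsymbol{\Sigma^1_1}$-Completeness for Distal Transformations]{The
Isomorphism Problem for Ergodic Distal Transformations is Analytic-Complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study isomorphism of ergodic distal transformations. At height one this
relation is Borel, by the theorem of Halmos and von Neumann. We show that at
height two it is $\boldsymbol{\Sigma^1_1}$-complete, even for transformations
with quasi-discrete spectrum which are all spectrally isomorphic. The same is
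true of topological conjugacy of minimal distal homeomorphisms. The proof turns
a direct summand of a torsion-free abelian group into a time reversal. It also
gives a short new proof of the theorem of Foreman, Rudolph and Weiss.
\end{abstract}

\maketitle

\section{Introduction}

Two invertible measure-preserving transformations are \textit{isomorphic} if an
isomorphism of the underlying probability spaces carries one to the other. Von
Neumann~\cite{vN} asked for a classification of the ergodic transformations up to
isomorphism. The natural way to approach this is one class at a time, and Halmos
and von Neumann~\cite{HvN} began with the following class.

\head{Definition 1.1} A transformation has \textit{discrete spectrum} if its
eigenfunctions span $L^2$.
\medskip

They proved that an ergodic transformation with discrete spectrum is determined
by its countable group of eigenvalues. Isomorphism is therefore a Borel relation
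on this class, and each member is isomorphic to its inverse. (Anzai~\cite{An}
found an ergodic transformation which is not.) The next class to be understood
came from iterating the definition of an eigenfunction.

\head{Definition 1.2} Constants of modulus one are \textit{quasi-eigenfunctions of
order $0$} for $S$. A function $f$ of modulus one is a quasi-eigenfunction of
order $d+1$ if $(f\circ S)/f$ is one of order $d$. If the quasi-eigenfunctions (of
order $d$) span $L^2$, then $S$ has \textit{quasi-discrete spectrum} (of order $d$).
\medskip

Abramov~\cite{Ab} gave complete algebraic invariants for the totally ergodic
transformations with quasi-discrete spectrum, and Hahn and Parry~\cite{HP} proved
the topological counterpart. These systems are the simplest members of a larger
class, which forms the structured half of the Furstenberg--Zimmer theory.

\head{Definition 1.3} An ergodic transformation, or a minimal homeomorphism, is
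\textit{distal} if it is obtained from the one-point system by a tower of
isometric extensions, with inverse limits at limit stages. Its \textit{height} is
the length of the shortest such tower.
\medskip

Extensions by compact groups are isometric, and height one means discrete
spectrum. Beleznay and Foreman~\cite{BF1,BF2} showed that every countable height
occurs and that the class of distal systems is not Borel.

Another line of work shows that certain classifications are impossible.
Hjorth~\cite{Hj} proved that isomorphism is not Borel if non-ergodic
transformations are allowed. He also proved that ergodic distal transformations
of height two cannot be classified by countable structures, a property which is
compatible with isomorphism being Borel. Foreman, Rudolph and Weiss~\cite{FRW}
then showed, by an intricate symbolic construction, that the set of ergodic
transformations isomorphic to their inverses is analytic-complete. Isomorphism
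has since been shown to be non-Borel for diffeomorphisms of the torus~\cite{FW},
for weakly mixing transformations~\cite{Ku}, and for actions of nonamenable
groups~\cite{GL}. In topological dynamics, conjugacy of Cantor minimal systems is
not Borel~\cite{DKKKG} and is bireducible with graph isomorphism~\cite{DDSWY};
see~\cite{MC} for general minimal systems. Foreman~\cite{Fo} surveys the program of
finding the border between the Borel and the non-Borel classification problems.

These theorems do not say on which side of the border the distal systems lie. (A
distal Cantor minimal system, for instance, is just a rotation.) As far as we
know, it has been open whether isomorphism is Borel for distal systems of any
height above one. We shall see that it fails to be Borel at the first opportunity,
inside the class that Abramov classified.

The key idea is taken from Riggs~\cite{Ri}, who built from a tree a torsion-free
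abelian group which is decomposable iff the tree has an infinite path. In his
group a decomposition assigns to each level of the tree a finite linear
combination of nodes. Divisibility conditions, called \textit{links}, make the
coefficient of each node equal to the sum of the coefficients of its children, so
a nonzero coefficient can be followed forever. We prove a version of this in which
the prospective summand does not depend on the tree. We then make that summand the
eigenvalue group of an affine transformation, and find that a splitting is the
same thing as a reversal of time. For related uses of abelian groups, see Downey
and Montalb\'an~\cite{DM} on isomorphism, Melnikov~\cite{Me} on Pontryagin duals,
and Bergfalk, Lupini and Panagiotopoulos~\cite{BLP} on the complexity of group
extensions.

After reviewing some logic and algebra, we give an irreversible example of rank
3, and use it to show that isomorphism in finite rank is
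$\boldsymbol{\Sigma^0_3}$-complete. We then turn to infinite rank and prove that:
\medskip

1) isomorphism is analytic-complete for ergodic transformations with
quasi-discrete spectrum of order two, even within one spectral isomorphism class,

2) topological conjugacy is analytic-complete for minimal distal homeomorphisms of
height two,

3) for each integer $n\neq0,1$, the set of ergodic $S$ which are isomorphic to
$S^n$ is analytic-complete, and

4) both relations are analytic-complete for minimal distal affine maps of the
infinite torus $\T^\omega$.
\medskip

The case $n=-1$ of 3) is the theorem of~\cite{FRW}, which our proof does not use.

\section{Some Descriptive Complexity Classes}

A subset of a Polish space is $\boldsymbol{\Sigma^0_3}$ if it is a countable union
of $G_\delta$ sets. It is \textit{analytic}, or $\boldsymbol{\Sigma^1_1}$, if it is
a projection of a Borel set. A set in one of these classes is \textit{complete} if
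every subset of $2^\omega$ in the class is a preimage of it under a continuous map.
For analytic sets it is equivalent to allow Borel maps~\cite{Ke2}. An
analytic-complete set is not Borel.

We use two standard examples~\cite[\S23.A, \S27.A]{Ke}. The set of
$t\in2^{\omega\times\omega}$ in which all but finitely many rows contain a $1$ is
$\boldsymbol{\Sigma^0_3}$-complete. The set of trees $T\subseteq\omega^{<\omega}$
with an infinite path is analytic-complete.

Let $\T$ be the multiplicative circle group. Measure-preserving transformations
are regarded as points of the Polish group $\Aut([0,1])$, with Lebesgue measure
and the weak topology. Homeomorphisms of compact metrizable spaces are coded by
closed shift-invariant subsets of $(\T^\omega)^{\Z}$, with the Vietoris topology.
Isomorphism and topological conjugacy are analytic relations on these spaces.

We call such a relation \textit{analytic-complete on a class} if there is a Borel
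map sending each tree to a pair from the class, such that the pair is related iff
the tree has an infinite path. In that case no Borel set agrees with the relation
on the class.

\section{Algebra and Dynamics Background}

Apart from the coding in Lemma 3.5, the material in this section is due to
Abramov~\cite{Ab} and to Hahn and Parry~\cite{HP}. We include the proofs because
they are short.

\head{Definition 3.1} A \textit{triple} $(A,D,\alpha)$ consists of
\begin{itemize}
\item a nonzero countable torsion-free abelian group $A$,
\item an endomorphism $D$ of $A$ such that each element is killed by some power
of $D$, and
\item a homomorphism $\alpha:A\to\T$ which is injective on $K=\ker D$.
\end{itemize}
Its \textit{rank} is the rank of $A$. Its \textit{transformation} is the map $S$ of
the compact group $\widehat A=\mathrm{Hom}(A,\T)$ given by
$$(S\chi)(a)=\alpha(a)\,\chi(a+Da).$$

Since $1+D$ is an automorphism of $A$, the map $S$ is an affine homeomorphism and
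preserves Haar measure. The functions $e_a(\chi)=\chi(a)$ form an orthonormal
basis of $L^2(\widehat A)$, and
\begin{equation}\label{shift}
e_a\circ S=\alpha(a)\,e_{a+Da}.
\end{equation}

\head{Proposition 3.2} The map $S$ is minimal and uniquely ergodic. If $D^d=0$, it
has quasi-discrete spectrum of order $d$ and is distal of height at most $d$. If
$D^2=0$ and $D\ne0$, its spectrum consists of the simple eigenvalues $\alpha(K)$
and a Lebesgue part of countably infinite multiplicity.

\step{Proof} Let $a\neq0$, and let $m$ be largest with $D^ma\ne0$. Iterating
(\ref{shift}) gives
$$e_a(S^j\chi)=\prod_{l\le m}\chi(D^la)^{\binom jl}\,\alpha(D^la)^{\binom j{l+1}}.$$
Now $D^ma$ is a nonzero element of $K$, so $\alpha(D^ma)$ has infinite order. The
product is thus $\exp(2\pi iP(j))$ for a nonconstant real polynomial $P$ with
irrational leading coefficient. By Weyl's theorem its averages tend to $0$ for
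every $\chi$. Hence every invariant probability measure gives $e_a$ integral $0$,
and is Haar measure. Haar measure has full support, so $S$ is minimal.

If $D^d=0$, then (\ref{shift}) shows that each $e_a$ is a quasi-eigenfunction of
order $d$. Restricting characters to the subgroups $\ker D^j$ gives a tower of $d$
extensions. The step from $\ker D^j$ to $\ker D^{j+1}$ is an extension by the
compact group of characters of $\ker D^{j+1}/\ker D^j$.

Finally, let $D^2=0\ne D$. For $a\in K$, the function $e_a$ has eigenvalue
$\alpha(a)$. For $a\notin K$, the orbit $\{a+jDa:j\in\Z\}$ is infinite and spans a
copy of the bilateral shift. Distinct multiples of such an $a$ lie in distinct
orbits, so there are infinitely many copies.
\done

\head{Lemma 3.3} Suppose that $0\neq f\in L^2(\widehat A)$ and $f\circ S=c\,e_bf$,
where $c\in\T$ and $b\in A$. Then $f$ is a multiple of some $e_a$.

\step{Proof} Write $f=\sum f_ae_a$ and put $\Theta(a)=a+Da-b$. Comparing
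coefficients of $e_{a+Da}$ gives $\alpha(a)f_a=cf_{\Theta(a)}$. With $\delta=Da-b$
we have
$$\Theta^j(a)=a+j\delta+\tbinom j2D\delta+\tbinom j3D^2\delta+\cdots.$$
The nonzero terms of the sequence $\delta,D\delta,D^2\delta,\dots$ are linearly
independent. So if $\delta\ne0$, the elements $\Theta^j(a)$ are distinct. Their
coefficients in $f$ all have modulus $|f_a|$, which forces $f_a=0$.

Thus $f_a\neq0$ implies that $Da=b$, and then that $\alpha(a)=c$. At most one $a$
satisfies both equations, because $\alpha$ is injective on $K$.
\done

A \textit{morphism} from $(A',D',\alpha')$ to $(A,D,\alpha)$ is a homomorphism
$\psi:A'\to A$ such that $\psi D'=D\psi$ and $\alpha\circ\psi=\alpha'$ on
$\ker D'$.

\head{Theorem 3.4} Let $S$ and $S'$ be the transformations of two triples. If $S'$
is a measure-theoretic factor of $S$, there is a morphism $A'\to A$. Moreover, the
following are equivalent:
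\begin{enumerate}
\item $S$ and $S'$ are topologically conjugate,
\item $S$ and $S'$ are isomorphic,
\item there is a bijective morphism $A'\to A$.
\end{enumerate}

\step{Proof} Let $\Phi:\widehat A\to\widehat{A'}$ be a factor map, and for $a\in A'$
put $f=e_a\circ\Phi$. Then
$$f\circ S=\alpha'(a)\,(e_{D'a}\circ\Phi)\,f.$$
By Lemma 3.3 and induction on the least power of $D'$ that kills $a$, we can write
$e_a\circ\Phi=t(a)e_{\psi a}$ with $t(a)\in\T$ and $\psi a\in A$. Both $t$ and
$\psi$ are homomorphisms. By (\ref{shift}), the equation $\Phi S=S'\Phi$ now says
exactly that
\begin{equation}\label{phase}
\psi D'=D\psi\quad\text{and}\quad\alpha'(a)\,t(D'a)=\alpha(\psi a)
\text{ for all }a\in A'.
\end{equation}
So $\psi$ is a morphism. If $\Phi$ is invertible, composition with it carries an
orthonormal basis to an orthonormal basis, and $\psi$ is bijective. This proves
the first assertion and (2)$\Rightarrow$(3).

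Given a bijective morphism $\psi$, the character $(\alpha\circ\psi)/\alpha'$ is
trivial on $\ker D'$. The second equation in (\ref{phase}) therefore defines a
character $t$ of $D'A'$, which extends to $A'$ because $\T$ is divisible. Then
$\Phi(\chi)=t\cdot(\chi\circ\psi)$ is a topological conjugacy. Lastly,
(1)$\Rightarrow$(2) follows from unique ergodicity.
\done

The triples with underlying set $\omega$ form a Polish space, since the conditions
in Definition 3.1 are $G_\delta$. The next lemma allows us to work with triples
from now on.

\head{Lemma 3.5} There are Borel maps assigning to each triple an element of
$\Aut([0,1])$ isomorphic to $S$, and a subshift of $(\T^\omega)^\Z$ conjugate to
$S$.

\step{Proof} Regard Haar measure on $\widehat A$ as an atomless measure $\mu$ on
$\T^\omega$. The integral of $\prod_i\chi(a_i)^{m_i}$ is $1$ if $\sum m_ia_i=0$ in
$A$, and is $0$ otherwise. So $\mu$ is a Borel function of the triple. Also,
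$S\chi$ is jointly Borel in the triple and $\chi$.

Fix a Borel bijection of $\T^\omega$ with $[0,1]$. The distribution function of
$\mu$ identifies it with Lebesgue measure, and this function and its quantile
inverse are jointly Borel. Transporting $S$ gives the first map. For the second,
take the support of the image of $\mu$ under $\chi\mapsto(S^j\chi)_{j\in\Z}$.
\done

\section{An Example of an Irreversible Transformation}

Let $x,y,z$ be a basis of $\Q^3$, and for each prime $p$ let
$c_p=\lfloor\sqrt p\rfloor$. Let $A$ be the group generated by $x$, $y$, $\Q z$, and
the elements
$$\frac{y+c_px}{p}\qquad(p\text{ prime}).$$
Define $D$ by $Dy=z$ and $Dx=Dz=0$. Let $\alpha$ be an injective character of
$\Q^3$. (Any countable rational vector space has one: map a basis to reals which
are linearly independent together with $1$, and compose with
$u\mapsto e^{2\pi iu}$.)

We claim that the transformation of this triple is not isomorphic to its inverse.
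The reason is the following proposition, which connects powers of $S$ with direct
summands of $A$.

\head{Proposition 4.1} Let $(A,D,\alpha)$ be any triple with $D^2=0$, and let
$n\neq0,1$ be an integer.
\begin{enumerate}
\item If $S^n$ is a measure-theoretic factor of $S$, there is a homomorphism
$\rho:A\to K$ which is multiplication by $n-n^2$ on $K$.
\item If $K$ is a direct summand of $A$ and $nA=A$, then $S^n$ is topologically
conjugate to $S$.
\end{enumerate}

\step{Proof} By (\ref{shift}), $S^n$ is the transformation of the triple
$(A,nD,\alpha_n)$, where
$$\alpha_n(a)=\alpha(a)^n\,\alpha(Da)^{n(n-1)/2}.$$
Note that $\ker(nD)=K$, and that $\alpha_n(k)=\alpha(nk)$ for $k\in K$.

For (1), Theorem 3.4 gives an endomorphism $\psi$ of $A$ with $D\psi=n\psi D$ and
$\alpha(\psi k)=\alpha(nk)$ for $k\in K$. The first equation shows that
$\psi K\subseteq K$, so the second shows that $\psi$ is multiplication by $n$ on
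$K$. Since $DA\subseteq K$, it follows that $D\psi=n^2D$. Hence $\rho=\psi-n^2$ maps
$A$ into $K$, and it equals $n-n^2$ on $K$.

For (2), write $A=K\oplus B$. Let $\psi$ be multiplication by $n$ on $K$ and by
$n^2$ on $B$. This is an automorphism because $nA=A$. It satisfies
$D\psi=n^2D=n\psi D$ and $\alpha\circ\psi=\alpha_n$ on $K$, so Theorem 3.4 applies.
\done

We return to the example. Call a rational number \textit{$p$-integral} if $p$ does
not divide its denominator. If $ux+vy+wz$ is a generator of $A$, then $u-c_pv$ is
$p$-integral. The same is then true for every element of $A$, so the
$x$-coordinate of each element of $K$ is $p$-integral.

Suppose that $S$ is isomorphic to $S^{-1}$, and take $\rho:A\to K$ equal to $-2$ on
$K$. Let $u/v$ be the $x$-coordinate of $\rho(y)$, with $u,v\in\Z$. Applying $\rho$
to $(y+c_px)/p$, we find that
\begin{equation}\label{divides}
p\mid u-2vc_p.
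\end{equation}
But $0<|u-2vc_p|<p$ for all large $p$. This contradiction proves the claim.

\section{Systems of Finite Rank}

In finite rank a morphism is determined by finitely many of its values, and this
keeps the isomorphism problem Borel.

\head{Theorem 5.1} The set of pairs of triples of finite rank whose
transformations are isomorphic is $\boldsymbol{\Sigma^0_3}$-complete.

\step{Proof} Fix finite tuples $\bar a'$ and $\bar a$ of the same length. The
statement that they are maximal linearly independent in $A'$ and $A$ is a
$G_\delta$ condition on the pair of triples. When it holds, $\bar a'\mapsto\bar a$
defines a linear bijection $\psi$ of the rational spans. The relation
$\psi(b')=b$ is open, since it says that there are integers $m\ne0$ and $m_i$ with
$mb'=\sum m_ia_i'$ and $mb=\sum m_ia_i$.

It follows that ``$\psi$ maps $A'$ onto $A$ and is a morphism'' is a $G_\delta$
condition. By Theorem 3.4, our set is the union of these $G_\delta$ sets over all
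$\bar a'$ and $\bar a$. It remains to prove hardness.

\step{Construction} Given $t\in2^{\omega\times\omega}$, let $P$ contain the $i$th
prime iff the $i$th row of $t$ contains a $1$. Let $A_P$ be generated by the group
of Section 4 and the elements $x/p$ for $p\in P$. Keep $D$ and $\alpha$ as before,
and call the transformation $S_P$. We can list $A_P$ without repetition as we read
$t$, so the triples of $S_P$ and $S_P^{-1}$ depend continuously on $t$.

\step{Verification} For $p\notin P$, the $x$-coordinates of elements of $K$ are
still $p$-integral. If $S_P$ is isomorphic to its inverse, (\ref{divides}) holds
for all such $p$, and so $P$ is cofinite.

Conversely, if $P$ is cofinite, choose an integer $m$ with $p\mid m+c_p$ for every
$p\notin P$. The linear map which fixes $x$ and $z$ and sends $y$ to $mx$ takes each
generator of $A_P$ into $K$. Thus $K$ is a direct summand, and $S_P$ is isomorphic
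to its inverse by Proposition 4.1.
\done

\section{Systems of Infinite Rank}

In infinite rank a projection onto $K$ involves infinitely many choices. We use
links to arrange these choices along a tree.

\head{Theorem 6.1} Fix an integer $n\ne0,1$. There is a Borel map sending each tree
$T\subseteq\omega^{<\omega}$ to a triple $(A_T,D,\alpha)$, with $D^2=0\neq D$ and
$nA_T=A_T$, such that $K$ and $\alpha\rest K$ do not depend on $T$. For the
transformation $S_T$ of this triple, the following are equivalent:
\begin{enumerate}
\item $T$ has an infinite path,
\item $S_T^n$ is topologically conjugate to $S_T$,
\item $S_T^n$ is isomorphic to $S_T$,
\item $S_T^n$ is a measure-theoretic factor of $S_T$.
\end{enumerate}

\step{Proof} We construct $A_T$ so that $K$ is a direct summand iff $T$ has an
infinite path, and then apply Proposition 4.1.

\step{Construction of $A_T$} Let $W$ be the rational vector space with basis
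$$x_\sigma\ \ (\sigma\in\omega^{<\omega}),\qquad y_j,\ z_j\ \ (j\in\omega).$$
Choose distinct primes $p_j$, $q_j$, $r_\sigma$ and $s$, none of which divides $n$.
For every prime $p\nmid n$ we define a linear map $\varphi_p:W\to W$. It kills all
the $z_j$, and it fixes the other basis elements, with the following exceptions:
\begin{itemize}
\item $\varphi_{p_j}$ kills $y_j$ and every $x_\sigma$ with $|\sigma|=j$.
\item $\varphi_{q_j}$ sends $y_{j+1}$ to $y_j$, and sends $x_\tau$ to
$x_{\tau\rest j}$ whenever $|\tau|=j+1$.
\item $\varphi_{r_\sigma}$ kills every $x_\tau$ with $\tau\ne\sigma$. If
$\sigma\notin T$, it also kills $y_{|\sigma|}$.
\item $\varphi_s$ sends $y_0$ to $x_\emptyset$.
\end{itemize}
Each $\varphi_p$ is idempotent and has an integer matrix. Let
$$A_T=\{w\in W:\varphi_p(w)\text{ has $p$-integral coordinates for every prime }
p\nmid n\}.$$

This group contains every basis element and every $\Q z_j$, and $nA_T=A_T$. For
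$p\nmid n$, an element $w\in A_T$ is divisible in $A_T$ by all powers of $p$ iff
$\varphi_p(w)=0$. In particular, $y_{j+1}-y_j$ and $x_\tau-x_{\tau\rest j}$ (for
$|\tau|=j+1$) are infinitely divisible by $q_j$. These are our links.

\step{Construction of $S_T$} Define $D$ by $Dy_j=z_j$ and $Dx_\sigma=Dz_j=0$. Then
$DA_T\subseteq A_T$ and $D^2=0$. Fix an injective character $\alpha$ of $W$. The
kernel $K$ consists of the elements of $A_T$ in the span of the $x_\sigma$ and the
$z_j$. On that span the maps $\varphi_p$ do not depend on $T$, so neither does $K$.

The relation $w\in A_T$ is Borel in $T$. Listing $A_T$ in the order of a fixed
enumeration of $W$ gives a Borel map from trees to triples.

\head{Lemma 6.2} If $T$ has an infinite path, then $K$ is a direct summand of
$A_T$. If some homomorphism $A_T\to K$ is multiplication by a nonzero integer on
$K$, then $T$ has an infinite path.

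\step{Proof} Let $\pi$ be an infinite path. Let $\rho$ be the linear map which fixes
the $x_\sigma$ and $z_j$ and sends $y_j$ to $x_{\pi\rest j}$. We check that $\rho$
preserves each $\ker\varphi_p$. That kernel is spanned by vectors which $\rho$
fixes, together with at most one further vector:
\begin{itemize}
\item For $p_j$ it is $y_j$, whose image $x_{\pi\rest j}$ is on level $j$.
\item For $q_j$ it is $y_{j+1}-y_j$, whose image is the link
$x_{\pi\rest(j+1)}-x_{\pi\rest j}$.
\item For $r_\sigma$ with $\sigma\notin T$ it is $y_{|\sigma|}$, whose image is some
$x_\tau$ with $\tau\in T$, so that $\tau\ne\sigma$.
\item For $s$ it is $y_0-x_\emptyset$, whose image is $0$.
\end{itemize}
In each case the image lies in $\ker\varphi_p$. Since $\varphi_p$ is idempotent, we
get $\varphi_p\rho=\varphi_p\rho\varphi_p$. The matrix of $\varphi_p\rho$ has integer
entries, so $\varphi_p\rho(w)$ has $p$-integral coordinates whenever $\varphi_p(w)$
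does. Thus $\rho$ is a projection of $A_T$ onto $K$.
\medskip

Now suppose that a homomorphism $A_T\to K$ equals $m\neq0$ on $K$. Extend it
linearly to $W$, divide it by $m$, and call the result $\rho$. Then $\rho$ fixes each
$x_\sigma$. The space $\ker\varphi_p$ is spanned by the elements of $A_T$ which are
infinitely divisible by $p$, and homomorphisms preserve divisibility. Hence $\rho$
preserves each $\ker\varphi_p$.

Modulo the span of the $z$'s, write
$$\rho(y_j)=\sum_\sigma c^j_\sigma x_\sigma,$$
a finite sum with rational coefficients. The four kinds of primes give four facts:
\begin{itemize}
\item Since $y_j\in\ker\varphi_{p_j}$, we have $c^j_\sigma=0$ unless $|\sigma|=j$.
\item If $|\sigma|=j$ and $\sigma\notin T$, then $y_j\in\ker\varphi_{r_\sigma}$, so
$c^j_\sigma=0$.
\item Since $y_0-x_\emptyset\in\ker\varphi_s$, we have $c^0_\emptyset=1$.
\item Since $y_{j+1}-y_j\in\ker\varphi_{q_j}$, every $\sigma$ of length $j$ satisfies
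$$c^j_\sigma=\sum_{i\in\omega}c^{j+1}_{\sigma^\frown i}.$$
\end{itemize}
So the root has a nonzero coefficient, and every node with a nonzero coefficient
lies in $T$ and has a child with a nonzero coefficient. Starting at the root and
always moving to such a child, we obtain an infinite path through $T$.
\done

\step{Verification} If $T$ has an infinite path, then $K$ is a direct summand by
Lemma 6.2, and Proposition 4.1(2) gives (2). Theorem 3.4 gives
(2)$\Rightarrow$(3), and (3)$\Rightarrow$(4) is trivial. If (4) holds,
Proposition 4.1(1) gives a homomorphism $A_T\to K$ which equals $n-n^2\neq0$ on
$K$. By Lemma 6.2, $T$ has an infinite path. This proves Theorem 6.1.
\done

\head{Corollary 6.3}
\begin{enumerate}
\item Isomorphism is analytic-complete on the ergodic transformations with
quasi-discrete spectrum of order two, and hence on the ergodic distal
transformations of height two. This remains true within a single spectral
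isomorphism class.
\item Topological conjugacy is analytic-complete on the uniquely ergodic minimal
distal homeomorphisms of height two.
\item For each integer $n\ne0,1$, the set of ergodic $S$ isomorphic to $S^n$ is
analytic-complete.
\end{enumerate}

\step{Proof} Apply Lemma 3.5 to the triples of Theorem 6.1. The set in (3) is
analytic, and $T\mapsto S_T$ is the required reduction. For (1) and (2), take $n=-1$
and use $T\mapsto(S_T,S_T^{-1})$. By Proposition 3.2, all these transformations have
the same simple eigenvalues $\alpha(K)$, and the rest of their spectrum is countable
Lebesgue. They are therefore spectrally isomorphic, and their height is exactly
two.
\done

The compact groups $\widehat{A_T}$ vary with the tree. We finish by moving the
construction to the fixed space $\T^\omega$, the dual of the free abelian group of
rank $\omega$. This costs one more level of the tower.

\head{Theorem 6.4} On the transformations of triples with $A$ free of rank
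$\omega$, isomorphism and topological conjugacy are Borel when $D^2=0$ and
analytic-complete when $D^3=0$.

\step{Proof} Suppose that $A$ is free and $D^2=0$. Then $A/K\cong DA$ is free, so
$A=K\oplus B$, and $D$ maps $B$ isomorphically onto $DA$. Up to a bijective morphism,
the triple is therefore determined by the pair $DA\subseteq K$ together with
$\alpha\rest K$. By Theorem 3.4, the countable sets $\alpha(K)$ and $\alpha(DA)$ are
complete invariants, and equality of these sets is a Borel condition.

\step{Construction} Let $A=A_T$ and $K$ be as in Theorem 6.1, with $n=-1$. Let
$F=F_0\oplus F_1$, where $F_0$ and $F_1$ are free of rank $\omega$, and write
$f=f_0+f_1$ accordingly. Map the basis of $F_0$ onto $K$ and the basis of $F_1$ onto
$A$, using our enumerations. This defines a surjection $\eta:F\to A$. Define also
$$\eta':F\to K\oplus A/K,\qquad\eta'(f)=(\eta f_0,\ \eta f_1+K).$$
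Put $R=\ker\eta$ and $R'=\ker\eta'$, and fix an injective character $\beta$ of
$F\oplus F_1$. Let
$$C=R\oplus F\oplus F_1,\qquad E(r,f,g)=(0,r,f_1),\qquad\gamma(r,f,g)=\beta(f,g).$$
Then $C$ is free, $E^3=0$, and $\ker E=0\oplus F_0\oplus F_1$. So $(C,E,\gamma)$ is a
triple. Define $(C',E',\gamma')$ in the same way from $R'$.

A subgroup of $F$ has a canonical basis: for each $i$, take the first element (if
there is one) whose last nonzero coordinate is the $i$th and has the least possible
positive value. Both transformations thus become affine maps of $\T^\omega$ which
depend on $T$ in a Borel way.

\step{Verification} If $T$ has an infinite path, let $\rho$ be a projection of $A$
onto $K$. Since $F_1$ is free, there is $h:F_1\to F_0$ with $\eta h=\rho\eta$ on $F_1$.
The automorphism $\theta(f)=f+hf_1$ of $F$ satisfies
$$\eta'\theta(f)=(\rho\eta f,\ \eta f+K).$$
The right side vanishes iff $\eta f=0$, so $\theta R=R'$. Then
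$(r,f,g)\mapsto(\theta r,\theta f,g)$ is a bijective morphism $C\to C'$.

Conversely, let $\psi:C\to C'$ be a morphism. It is the identity on $\ker E$, because
$\beta$ is injective. For $f\in F$ we have $E(0,f,0)\in\ker E$, and it follows that
$\psi(0,f,0)-(0,f,0)\in\ker E'$. Let $\theta f$ be the middle coordinate of
$\psi(0,f,0)$. Then $\theta$ is an endomorphism of $F$ which fixes $F_0$ pointwise.

For $r\in R$ we have $\psi(0,r,0)=E'\psi(r,0,0)$, so $\theta r\in R'$. The first
coordinate of $\eta'\theta$ is thus a homomorphism $F\to K$ which kills $R$ and agrees
with $\eta$ on $F_0$. It induces a projection of $A$ onto $K$, so $T$ has an infinite
path by Lemma 6.2.

By Theorem 3.4, the two maps of $\T^\omega$ are isomorphic iff they are topologically
conjugate iff $T$ has an infinite path.
\done

\begin{thebibliography}{99}

\bibitem{Ab} L. M. Abramov, \textit{Metric automorphisms with quasi-discrete
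spectrum}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{26} (1962), 513--530.

\bibitem{An} H. Anzai, \textit{On an example of a measure preserving transformation
which is not conjugate to its inverse}, Proc. Japan Acad. \textbf{27} (1951),
517--522.

\bibitem{BF1} F. Beleznay and M. Foreman, \textit{The collection of distal flows is
not Borel}, Amer. J. Math. \textbf{117} (1995), 203--239.

\bibitem{BF2} F. Beleznay and M. Foreman, \textit{The complexity of the collection of
measure-distal transformations}, Ergodic Theory Dynam. Systems \textbf{16} (1996),
929--962.

\bibitem{BLP} J. Bergfalk, M. Lupini and A. Panagiotopoulos, \textit{The definable
content of homological invariants I: Ext and $\lim^1$}, Proc. London Math. Soc.
\textbf{129} (2024).

\bibitem{DDSWY} X. Dai, W. Deng, Y. Shi, T. Wu and Y. Yang, \textit{The Borel
complexity of conjugacy for Cantor minimal systems}, arXiv:2609.12031.

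\bibitem{DKKKG} K. Deka, F. Garc\'ia-Ramos, K. Kasprzak, P. Kunde and D. Kwietniak,
\textit{The conjugacy and flip conjugacy problem for Cantor minimal systems},
arXiv:2609.14656.

\bibitem{DM} R. Downey and A. Montalb\'an, \textit{The isomorphism problem for
torsion-free abelian groups is analytic complete}, J. Algebra \textbf{320} (2008),
2291--2300.

\bibitem{Fo} M. Foreman, \textit{The complexity of the structure and classification
of dynamical systems}, arXiv:2203.10655.

\bibitem{FRW} M. Foreman, D. J. Rudolph and B. Weiss, \textit{The conjugacy problem
in ergodic theory}, Ann. of Math. \textbf{173} (2011), 1529--1586.

\bibitem{FW} M. Foreman and B. Weiss, \textit{Measure preserving diffeomorphisms of
the torus are unclassifiable}, arXiv:1705.04414.

\bibitem{GL} E. Gardella and M. Lupini, \textit{The complexity of conjugacy, orbit
equivalence, and von Neumann equivalence of actions of nonamenable groups},
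arXiv:1708.01327.

\bibitem{HP} F. Hahn and W. Parry, \textit{Minimal dynamical systems with
quasi-discrete spectrum}, J. London Math. Soc. \textbf{40} (1965), 309--323.

\bibitem{HvN} P. R. Halmos and J. von Neumann, \textit{Operator methods in classical
mechanics, II}, Ann. of Math. \textbf{43} (1942), 332--350.

\bibitem{Hj} G. Hjorth, \textit{On invariants for measure preserving
transformations}, Fund. Math. \textbf{169} (2001), 51--84.

\bibitem{Ke} A. S. Kechris, \textit{Classical Descriptive Set Theory}, Springer, 1995.

\bibitem{Ke2} A. S. Kechris, \textit{On the concept of
$\boldsymbol{\Pi^1_1}$-completeness}, Proc. Amer. Math. Soc. \textbf{125} (1997),
1811--1814.

\bibitem{Ku} P. Kunde, \textit{Anti-classification results for weakly mixing
diffeomorphisms}, arXiv:2303.12900.

\bibitem{Me} A. Melnikov, \textit{Computable topological groups and Pontryagin
duality}, Trans. Amer. Math. Soc. \textbf{370} (2018), 8709--8737.

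\bibitem{vN} J. von Neumann, \textit{Zur Operatorenmethode in der klassischen
Mechanik}, Ann. of Math. \textbf{33} (1932), 587--642.

\bibitem{Ri} K. Riggs, \textit{The decomposability problem for torsion-free abelian
groups is analytic-complete}, Proc. Amer. Math. Soc. \textbf{143} (2015), 3631--3640.

\bibitem{MC} \textit{The Borel complexity of conjugacy for minimal compact systems},
preprint, arXiv:2612.11836.

\end{thebibliography}

\end{document}
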